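\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\Rob}{\mathrm{Rob}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\begin{frontmatter}
\title{On the inverse Galois problem for $p$-adic differential equations}
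\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the linear algebraic groups that occur as Galois groups of solvable differential modules over the Robba ring. The identity component of such a group is known to be commutative if the module has a Frobenius structure, or if its exponents satisfy a non-Liouville condition. We show that without these assumptions a connected group occurs if and only if it has no quotient $\Ga^2$, and we give the criterion for disconnected groups as well. We also prove an analogue of Abhyankar's conjecture for overconvergent isocrystals on affine curves with a nonconstant invertible function, for a class of groups containing all connected groups and all groups with semisimple identity component.
\end{abstract}
\begin{keyword}
$p$-adic differential equations; local monodromy; Liouville exponents; Abhyankar's conjecture
\end{keyword}
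\end{frontmatter}

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\R$ be the Robba ring with coefficients in an algebraic closure $C$ of $W(k)[1/p]$. An overconvergent isocrystal on a curve gives a solvable differential module over $\R$ at each point at infinity, and the Galois group of this module is its local monodromy group. If there is a Frobenius structure, this group is a quotient of $\mathrm{Gal}(k((t))^{\mathrm{sep}}/k((t)))\times\Ga$, by the local monodromy theorem of Andr\'e \cite{And02}, Kedlaya \cite{Ked04} and Mebkhout \cite{Meb02}. Without a Frobenius structure, there are two basic results. The first is the $p$-adic Fuchs theorem of Christol and Mebkhout.

\begin{thm}[\cite{CM97}; Theorem 13.6.1 in \cite{Ked10}]\label{fuchs}
Let $M$ be a differential module over $\R$ satisfying the Robba condition. Suppose that no difference of two elements of its exponent is a $p$-adic Liouville number, which is the case if $M$ has rank one or if the exponent is rational. Then $t\,d/dt$ acts on some basis of $M$ by a constant matrix, whose eigenvalues lie in $\ZZ_p$ and represent the exponent.
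\end{thm}

The second, due in this generality to Kedlaya, has no hypothesis on exponents.

\begin{thm}[Section 3.8 in \cite{Ked15}]\label{turrittin}
Let $M$ be a solvable differential module over $\R$. There is a finite separable extension of $k((t))$, with associated Robba ring $\R'$, such that $M\otimes\R'$ satisfies the Robba condition.
\end{thm}

If Theorem \ref{fuchs} applies to $M\otimes\R'$, the Galois group of $M$ has commutative identity component. It is well known that the conclusion of Theorem \ref{fuchs} can fail for Liouville exponents. One can still decompose a module along a Liouville partition of its exponent (\cite{Ked15}, \cite{KS17}, and \cite{Wan22} on polyannuli), but this does not describe the summands. To our knowledge, it has remained open which groups occur.

The same question has a complete answer in two neighbouring theories. Ramis \cite{Ram96} proved that a complex linear algebraic group is a differential Galois group over $\mathbb{C}(\{z\})$ if and only if its quotient by the subgroup generated by its tori is topologically cyclic (see \cite{MS96} and Chapter 11 of \cite{vdPS03}). He also proved a global version. Its model is Abhyankar's conjecture on finite covers of affine curves in characteristic $p$, proved by Raynaud \cite{Ray94} and Harbater \cite{Har94}.

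In this paper, we solve the local problem in the $p$-adic case. Write $\pi_0(G)=G/G^\circ$.

\begin{thm}\label{local}
Let $G$ be a linear algebraic group over $C$.
\begin{enumerate}[(1)]
\item $G$ is the Galois group of a differential module over $\R$ satisfying the Robba condition if and only if
\begin{enumerate}[(a)]
\item $\pi_0(G)$ is cyclic of order prime to $p$,
\item $\pi_0(G)$ acts trivially on $G^\circ/[G^\circ,G^\circ]$, and
\item $\dim\Hom(G^\circ,\Ga)\leq1$.
\end{enumerate}
\item $G$ is the Galois group of a solvable differential module over $\R$ if and only if it has a finite normal $p$-subgroup $P$ such that $G/P$ satisfies (a), (b) and (c).
\end{enumerate}
\end{thm}

In particular every connected reductive group occurs, and the connected groups that occur are exactly those in the theorem of Ramis.

We then pass to curves. Let $p(G)$ be the smallest closed subgroup of $G$ containing all elements of $p$-power order. The criterion below has the form used by Matzat and van der Put \cite{MvdP03} for iterative differential equations.

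\begin{thm}\label{global}
Let $X$ be a smooth connected affine curve over $k$, of genus $g$ with $s$ points at infinity, which has a nonconstant invertible function. Let $G$ be a linear algebraic group over $C$ such that $\pi_0(G)$ acts trivially on $\Hom(G^\circ,\Gm)$. Then $G$ is the monodromy group of an overconvergent isocrystal on $X$ if and only if $G/p(G)$ is topologically generated by $2g+s-1$ elements.
\end{thm}

For $k=\overline{\FF}_p$, the hypothesis on $X$ means that $s\geq2$. Neither hypothesis can be dropped (Remark \ref{limits}). Our isocrystals are not required to have a Frobenius structure. Many simple groups were already realized on $\Gm$ by the Bessel $F$-isocrystals of \cite{XZ22}.

The paper is organized as follows. In Section 1, we collect facts on exponents, prove a patching lemma for isocrystals, and reduce the inverse problem to groups generated by a torus, its weight vectors and a finite subgroup.

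In Section 2, we construct differential modules with prescribed connected Galois group. We start from a constant connection and apply infinitely many gauge transformations, each almost resonant with the exponents. This is a $p$-adic form of the approximation by conjugation method of Anosov and Katok \cite{AK70}. The main point is to control all rank one submodules of all tensor constructions of the limit.

In Section 3, we prove Theorems \ref{local} and \ref{global}.

\subsection*{Conventions}
\begin{enumerate}[(1)]
\item $K\subset C$ denotes a finite extension of $W(k)[1/p]$, with ring of integers $\OO$. We normalize $|p|=p^{-1}$ and put $\omega=p^{-1/(p-1)}$. Categories with coefficients in $C$ are direct limits over $K$. Thus each object is defined over some $K$, which we enlarge when needed.
\item For an interval $J\subset(0,\infty)$, $K_J$ is the ring of Laurent series converging for $|t|\in J$. We write $|\sum a_it^i|_\rho=\sup|a_i|\rho^i$ and $|\cdot|_J=\sup_{\rho\in J}|\cdot|_\rho$. We have $\R=\bigcup_{\alpha<1}K_{(\alpha,1)}$. The series in $\R$ with bounded coefficients form a field $\E^\dagger$, whose completion for $|\cdot|_1$ is $\E$. We put $\theta=t\,d/dt$.
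\item For $e$ prime to $p$, the rings $\R_e,\E_e^\dagger,\E_e$ are obtained by adjoining $\tau=t^{1/e}$. We put $\vartheta=\tau\,d/d\tau=e\theta$, and $\sigma$ is the automorphism $\tau\mapsto\zeta\tau$ for a fixed primitive $e$-th root of unity $\zeta$.
\item Algebraic groups are linear and defined over $C$. Topological generation refers to the Zariski topology. We write $m_W(V)$ for the multiplicity of an irreducible representation $W$ in $V$.
\end{enumerate}

\section{Preliminaries}

\subsection{Differential modules and exponents}

A differential module over $\R$ is a finite free module $M$ with an operator $\nabla$ satisfying the Leibniz rule for $\theta$. Let $F_\rho$ be the completion of $K(t)$ for $|\cdot|_\rho$. For $\rho<1$ close to $1$, the intrinsic radius of $M$ is
$$IR(M,\rho)=\frac{\omega\rho^{-1}}{|t^{-1}\nabla|_{\mathrm{sp},M\otimes F_\rho}}\in(0,1].$$
The module is \emph{solvable} if $IR(M,\rho)\to1$ as $\rho\to1$. It satisfies the \emph{Robba condition} if $IR(M,\rho)=1$ for all $\rho$ close to $1$, and we then call it a Robba module. We use the following facts from Chapters 6, 9 and 10 of \cite{Ked10}.
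\begin{enumerate}[(R1)]
\item Both classes are stable under subquotients, extensions, tensor products and duals.
\item $M$ is a Robba module if and only if $M\otimes\R_e$ is.
\item Every Robba module is the pullback of a Robba module under $t\mapsto t^p$ (the Frobenius antecedent of \cite{CD94}).
\item The pullbacks of a Robba module under two substitutions $t\mapsto f$ and $t\mapsto f'$ are isomorphic if $|f/f'-1|_\rho<1$ for $\rho$ close to $1$. The isomorphism is the Taylor series $\sum_j(f/f'-1)^j\binom{\nabla}{j}$.
\end{enumerate}

The ring of integers of $\E^\dagger$ is henselian with residue field $k((t))$. Hence a finite separable extension of $k((t))$ gives an extension $\R'$ of $\R$, which is a Robba ring in a new variable. In this way the representations of $I=\mathrm{Gal}(k((t))^{\mathrm{sep}}/k((t)))$ with open kernel form a full subcategory of the solvable modules, stable under subquotients (Chapters 15 and 19 of \cite{Ked10}). If $f\in\E^\dagger$ satisfies $|f|_1=1$ and its reduction has order $d$ in $t$, then
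\begin{equation}\label{dominant}
f=at^d(1+y),\qquad a\in\OO^\times,\qquad |y|_\rho<1\ \text{ for $\rho<1$ close to $1$}.
\end{equation}

Two finite multisets in $\ZZ_p$ are \emph{weakly equivalent} if there is a constant $c$ with the following property. For each $j\geq1$ there is a bijection between them under which corresponding elements differ, modulo $p^j$, by an integer in $[-cj,cj]$. A Robba module of rank $n$ has an exponent, which is a multiset of $n$ elements of $\ZZ_p$. It is unique up to weak equivalence. The union and the sumset of exponents are exponents of the direct sum and of the tensor product (Section 3.4 of \cite{Ked15}; Theorems 3.2, 3.3 and Lemma 3.4 of \cite{Wan22}). If $\{a\}$ is weakly equivalent to $\{0\}$, then $a\in\ZZ$ (Lemma 13.4.3 of \cite{Ked10}).

\begin{lem}\label{finite}
A Robba module with finite Galois group is a direct sum of modules $(\R,\theta+a)$ with $a\in\QQ\cap\ZZ_p$.
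\end{lem}
\begin{proof}
It suffices to treat the module $M$ attached to the regular representation of the Galois group. Let $n$ be its rank, $A$ an exponent, and $a\in A$. We have $M^{\otimes i}\cong M^{\oplus n^{i-1}}$, and $ia$ belongs to an exponent of $M^{\otimes i}$. So there is $c$ such that, for all $j\geq1$ and $1\leq i\leq n+1$, the number $ia$ differs modulo $p^j$ from an element of $A$ by an integer in $[-cj,cj]$. For each $j$, two values of $i$ give the same element of $A$. Hence $n!a$ is congruent modulo $p^j$ to an integer in $[-2n!cj,2n!cj]$, and so $n!a\in\ZZ$. By Theorem \ref{fuchs}, $M$ is a successive extension of modules of the stated form. It is semisimple because its Galois group is finite.
\end{proof}

\begin{lem}\label{approx}
Let $M$ be a differential module over $F_\rho$, and let $h$ be a diagonal matrix over $\ZZ_p$. Suppose that for each $\epsilon>0$ there is a basis in which $\nabla=\theta+h+R$ with $|R|_\rho\leq\epsilon$. Then $IR(M,\rho)=1$.
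\end{lem}
\begin{proof}
The operators $\binom{\theta}{i}=t^i(d/dt)^i/i!$ have norm at most $1$ on $F_\rho$. The same then holds for $\binom{\theta+h}{j}=\sum_i\binom{\theta}{i}\binom{h}{j-i}$. Fix $j$ and take $\epsilon=|j!|$. In the corresponding basis,
$$t^j(t^{-1}\nabla)^j=\nabla(\nabla-1)\cdots(\nabla-j+1)$$
differs from $j!\binom{\theta+h}{j}$ by an operator of norm at most $|j!|$. Thus $|t^{-1}\nabla|_{\mathrm{sp}}\leq|j!|^{1/j}\rho^{-1}$. The spectral norm does not depend on the basis, and $|j!|^{1/j}\to\omega$.
\end{proof}

\subsection{Overconvergent isocrystals on curves}

Let $X$ be a smooth connected affine curve of genus $g$ with points at infinity $x_1,\dots,x_s$. Lift its compactification to a smooth proper $\OO$-curve $\overline{\mathfrak X}$, and lift each $x_i$ to a section, again denoted by $x_i$, with local parameter $t_i$. Let $\widehat A$ be the $p$-adic completion of the coordinate ring of the complement of these sections, with $p$ inverted. Expansion in $t_i$ embeds $\widehat A$ isometrically in a copy $\E_{x_i}$ of $\E$. The Monsky--Washnitzer algebra of $X$ is
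$$A^\dagger=\{f\in\widehat A: f\in\E_{x_i}^\dagger\text{ for all }i\},$$
and $\widehat A$ is faithfully flat over it.

An overconvergent isocrystal on $X$ is a finite projective $A^\dagger$-module $M$ with a connection whose generic radius of convergence is $1$. This agrees with the usual definition (see \cite{Cre98}) by the continuity of the radius \cite{CD94}. The condition on the radius depends only on $M\otimes\widehat A$.

The next lemma is a patching statement of the usual kind, proved by a Birkhoff factorization.

\begin{lem}\label{patch}
Let $M$ be an overconvergent isocrystal on $X$. Let $N_1\subset M\otimes\E_{x_1}$ be an $\E_{x_1}^\dagger$-subspace, stable under the connection, such that $N_1\otimes\E_{x_1}=M\otimes\E_{x_1}$. Put $N_i=M\otimes\E_{x_i}^\dagger$ for $i>1$. Then
$$M'=\{v\in M\otimes\widehat A: v\in N_i\text{ for all }i\}$$
is an overconvergent isocrystal, with $M'\otimes\widehat A=M\otimes\widehat A$ and $M'\otimes\E_{x_i}^\dagger=N_i$ for all $i$.
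\end{lem}
\begin{proof}
Since $M'$ is stable under the connection, it suffices to prove that it is finite projective with the stated base changes. For this we forget the connection. Adding a projective complement to $M$, and its base change to each $N_i$, we may assume $M=(A^\dagger)^n$. Write $t=t_1$ and $N_1=\Phi^{-1}(\E_{x_1}^\dagger)^n$ with $\Phi\in\GL_n(\E_{x_1})$. As $\E^\dagger$ is dense in $\E$, we may take $\Phi=1+\Psi$ with $|\Psi|_1<1$.

We have $H^1(\overline{\mathfrak X},\OO(2gx_1))=0$. So for each $j>2g$ there is $f_j\in H^0(\overline{\mathfrak X},\OO(jx_1))$ with $f_j-t^{-j}\in t^{-2g}\OO[[t]]$. Define
$$S:\E_{x_1}\to\widehat A,\qquad S\Bigl(\sum a_it^i\Bigr)=\sum_{j>2g}a_{-j}f_j.$$
This map has norm at most $1$. Moreover $f-S(f)\in\E_{x_1}^\dagger$, and $S(f)\in\E_{x_i}^\dagger$ for $i>1$. By contraction, the equation $Z=-S(\Psi(1+Z))$ has a solution $Z\in\mathrm{M}_n(\widehat A)$ of norm less than $1$. The matrix
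$$\Phi(1+Z)=1+(1-S)(\Psi(1+Z))$$
has entries in $\E_{x_1}^\dagger$ and is invertible. Thus the columns of $1+Z$ are a basis of $\widehat A^n$ and of each $N_i$. Hence they are a basis of $M'$ over $A^\dagger$.
\end{proof}

\subsection{Monodromy groups}

Robba modules, solvable modules, and overconvergent isocrystals on $X$ form neutral Tannakian categories over $C$ (see \cite{And02}, \cite{Cre92}). Fix fibre functors, and let $\pi^\Rob$, $\pi^\sol$ and $\pi(X)$ be the resulting affine group schemes. An algebraic group is the Galois group, or monodromy group, of an object exactly when it is a quotient of the corresponding group $\pi$.

These categories are stable under extensions, so $H^1(\pi,-)$ is the cokernel of the connection. In particular it is right exact, and dimension shifting gives
\begin{equation}\label{cd}
H^2(\pi,W)=0\quad\text{for every representation $W$ of $\pi$}.
\end{equation}

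\begin{defn}
A \emph{$G$-object} is an exact tensor functor $F$ from $\Rep(G)$ to one of these categories. It defines a homomorphism $\pi\to G$ up to conjugacy, whose image is the \emph{monodromy group} of $F$.
\end{defn}

Composing $F$ with an exact tensor functor, such as a base change, replaces the monodromy group by a conjugate of a subgroup.

\begin{lem}\label{chevalley}
Let $F$ be a $G$-object and $N\subset G$ a closed normal subgroup. Suppose that for every $V\in\Rep(G)$, each rank one subobject of $F(V)$ lies in $F(V^N)$. Then the monodromy group of $F$ contains $N$.
\end{lem}
\begin{proof}
By Chevalley's theorem, the monodromy group is the stabilizer of a line in some $V$. This line defines a rank one subobject of $F(V)$, so it lies in $V^N$. Hence $N$ stabilizes it.
\end{proof}

From now on we fix a Levi decomposition $G=U\rtimes L$, where $U$ is the unipotent radical and $L$ is reductive, possibly disconnected. We regard $U^\ab=U/[U,U]$ as a representation of $L$. The following argument is standard in differential Galois theory (cf.\ \cite{Kov69}, \cite{MS96}).

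\begin{lem}\label{unip}
Let $\pi$ be an affine group scheme satisfying \eqref{cd}. A surjection $\pi\to L$ lifts to a surjection $\pi\to G$ if and only if $m_W(U^\ab)\leq\dim H^1(\pi,W)$ for all irreducible representations $W$ of $L$.
\end{lem}
\begin{proof}
Let $\pi'$ be the kernel of $\pi\to L$. Since $L$ is linearly reductive, $H^1(\pi,W)=\Hom(\pi',W)^L$. A lift to $U^\ab\rtimes L$ is a cocycle with values in $U^\ab=\bigoplus W^{m_W(U^\ab)}$, and it is surjective if and only if its restriction $\pi'\to U^\ab$ is. By Schur's lemma, this means that for each $W$ its $m_W(U^\ab)$ components are linearly independent in $H^1(\pi,W)$. This proves the lemma for $U^\ab\rtimes L$.

A homomorphism to $U^\ab\rtimes L$ lifts to $G$ along the lower central series of $U$, because the obstructions vanish by \eqref{cd}. Finally, $U$ is nilpotent, so a subgroup of $G$ mapping onto $G/[U,U]$ equals $G$.
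\end{proof}

\begin{defn}
Let $H$ be an algebraic group with Lie algebra $\mathfrak h$. A torus $T\subset H$ is \emph{admissible} if $\mathfrak h=\mathrm{Lie}(T)+[\mathfrak h,\mathfrak h]$, and the Lie algebra $[\mathfrak h,\mathfrak h]$ is generated by eigenvectors of $T$ of nonzero weight.
\end{defn}

Write $U^\ab=U_0\oplus U_1$ as a representation of $L$, where $U_0=(U^\ab)^{L^\circ}$, and put $G_1=U_1\rtimes L$.

\begin{lem}\label{torus}
Suppose that $\pi_0(G)$ acts trivially on $\Hom(G^\circ,\Gm)$. Then $L$ contains a torus $T$ which is admissible in $G_1$, and a finite subgroup $\Pi$ which centralizes $T$ and maps onto $\pi_0(G)$. We can choose $\Pi$ so that no proper subgroup of it maps onto $\pi_0(G)$.
\end{lem}
\begin{proof}
By assumption, the connected centre $Z$ of $L^\circ$ is central in $L$. Fix a pinning of $L^\circ$, let $\lambda$ be the sum of the positive coroots, and put $T=Z\cdot\lambda(\Gm)$. The stabilizer of the pinning in $L$ centralizes $T$ and meets every component of $L$. It has a finite subgroup meeting all of its own components (Lemme 5.11 of \cite{BS64}). Inside that subgroup, choose $\Pi$ minimal among those mapping onto $\pi_0(G)$.

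Let $\mathfrak l=\mathrm{Lie}(L)$, and let $\mathfrak n\subset\mathrm{Lie}(G_1)$ be the subalgebra generated by the eigenvectors of nonzero weight. It lies in the derived algebra. It contains all root spaces of $\mathfrak l$, hence $[\mathfrak l,\mathfrak l]$. An irreducible $L^\circ$-submodule $W$ of $U_1$ is nontrivial, so $\lambda$ or $Z$ acts nontrivially on it. As $W$ is also irreducible under $[\mathfrak l,\mathfrak l]$, we get $W\subset\mathfrak n$. Thus $\mathfrak n=U_1\oplus[\mathfrak l,\mathfrak l]$ is the derived algebra, and $\mathrm{Lie}(Z)$ is a complement.
\end{proof}

\section{Differential modules with large monodromy}

In this section, $H$ is an algebraic group with an admissible torus $T$, and $\gamma\in H$ centralizes $T$ and satisfies $\gamma^e=1$ with $e$ prime to $p$. Put $\Lambda=\Hom(\Gm,T)\otimes\ZZ_p\subset\mathrm{Lie}(T)$. A character $\chi$ of $T$ defines a linear map $\chi:\Lambda\to\ZZ_p$, which is open if $\chi\neq0$.

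\begin{prop}\label{key}
Let $\Lambda_0\subset\Lambda$ be a nonempty compact open set. There are $h\in\Lambda_0$, a series $\Omega\in\mathfrak h\otimes K[[\tau^{-1}]]$ converging for all $\tau\neq0$, and an element $B\in H^\circ(K\langle\tau^{-1}\rangle)$ with the following properties.
\begin{enumerate}[(1)]
\item For every $V\in\Rep(H)$, the operators $\Omega$ and $B$ on $V\otimes\E_e$ commute with $\gamma\otimes\sigma$, and $B(\vartheta+h)B^{-1}=\vartheta+\Omega$.
\item For every $V\in\Rep(H)$, the module $(V\otimes\R_e,\vartheta+\Omega)$ satisfies the Robba condition.
\item The $H$-object $V\mapsto(V\otimes\R_e,\vartheta+\Omega)$ has monodromy group $H^\circ$.
\end{enumerate}
\end{prop}

The proof occupies this section. If $[\mathfrak h,\mathfrak h]=0$, then $H^\circ=T$, and we take $B=1$ and $\Omega=h$, where $\chi(h)\notin\ZZ$ for all $\chi\neq0$. So assume $[\mathfrak h,\mathfrak h]\neq0$.

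\subsection{Construction}

Choose generators $E_1,\dots,E_l$ of the Lie algebra $[\mathfrak h,\mathfrak h]$ which are eigenvectors for both $T$ and $\gamma$, with nonzero weights $\chi_1,\dots,\chi_l$ for $T$. They shift weights, so they are nilpotent in every representation. We take $K$ so that $H$, $\gamma$ and the $E_i$ are defined over $K$ and $T$ is split.

Extend $E_n$ and $\chi_n$ to all $n\geq1$ with period $l$. A \emph{block} is a set $\{n_0+1,\dots,n_0+l\}$ with $l\mid n_0$. Choose radii $\rho_n\in(0,1)$, constant on each block, such that every number $1-1/i$ with $i\geq2$ is the radius of infinitely many blocks. Fix a norm $\|\cdot\|$ on the character lattice of $T$.

We construct positive integers $m_n$, nonempty compact open sets $\Lambda_0\supset\Lambda_1\supset\cdots$, and positive numbers $1=\delta_0\geq\delta_1\geq\cdots$ such that, with $m_0=1$,
\begin{equation}\label{mn}
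m_n\geq2m_{n-1},\qquad \rho_n^{m_n}\leq1/n,\qquad \Ad(\gamma)E_n=\zeta^{m_n}E_n,
\end{equation}
and such that every $h\in\Lambda_n$ satisfies
\begin{align}
|\chi_n(h)-m_n|&\leq\delta_{n-1}p^{-m_n^2},\label{res}\\
|\chi(h)+i|&\geq\delta_n\label{nonres}
\end{align}
for all $(\chi,i)\neq(0,0)$ with $\|\chi\|\leq n$ and $i\in\ZZ\cap[-2m_n^2,2m_n^2]$.

Suppose that step $n-1$ is done. The last condition in \eqref{mn} prescribes $m_n$ modulo $e$. The set $\chi_n(\Lambda_{n-1})$ is open in $\ZZ_p$ and $p\nmid e$, so it contains an integer $m_n$ satisfying \eqref{mn}. Then \eqref{res} defines a nonempty open subset of $\Lambda_{n-1}$. Remove from it the finitely many nowhere dense closed sets $\chi(h)+i=0$ occurring in \eqref{nonres}, and let $\Lambda_n$ be a ball in what remains. By compactness, \eqref{nonres} holds for some $\delta_n\in(0,\delta_{n-1}]$.

Now fix $h\in\bigcap_n\Lambda_n$. By \eqref{nonres},
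\begin{equation}\label{generic}
\chi(h)\notin\ZZ\quad\text{for all }\chi\neq0.
\end{equation}
Choose powers $a_n$ of $p$ with
\begin{equation}\label{an}
p^{-1}\leq|a_n|\rho_n^{-m_n}\leq1.
\end{equation}
Put $B_0=1$ and
$$X_n=a_n\tau^{-m_n}E_n,\qquad B_n=B_{n-1}\exp(X_n)\in H^\circ(K[\tau^{-1}]),\qquad d_n=\chi_n(h)-m_n.$$
Since $[\vartheta+h,X_n]=d_nX_n$, we have $\exp(X_n)(\vartheta+h)\exp(-X_n)=\vartheta+h-d_nX_n$. Therefore
\begin{equation}\label{conj}
B_n(\vartheta+h)B_n^{-1}=\vartheta+\Omega_n,\qquad \Omega_n=h-\sum_{j=1}^nd_j\Ad(B_{j-1})X_j.
\end{equation}

Let $V\in\Rep(H)$, with the supremum norm for a basis of eigenvectors of $T$, and let $J\subset(0,\infty)$ be a compact interval. Each $\exp(\pm X_n)$ acts on $V$ as a polynomial of bounded degree in $a_n\tau^{-m_n}$ with bounded coefficients. Also $|a_n|\leq1$ and $m_1+\dots+m_n\leq2m_n$. So there is $c=c(V,J)$ with
\begin{equation}\label{size}
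|B_n^{\pm1}|_J\leq p^{cm_n},\qquad |\Ad(B_{n-1})X_n|_J\leq p^{cm_n}.
\end{equation}
By \eqref{res}, the $\Omega_n$ converge on every such $J$ to a series $\Omega$. Put $R_n=B_n^{-1}(\Omega-\Omega_n)B_n$. For $n$ large, depending on $V$ and $J$, we obtain
\begin{equation}\label{small}
\begin{gathered}
B_n^{-1}(\vartheta+\Omega)B_n=\vartheta+h+R_n,\\
|R_n|_J\leq p^{2cm_n}\sup_{j>n}\delta_{j-1}p^{cm_j-m_j^2}\leq\delta_np^{-m_n^2}.
\end{gathered}
\end{equation}
Lemma \ref{approx} now gives Proposition \ref{key}(2).

We have $|a_n|\leq1/n$, so $|\exp(X_n)-1|_1\to0$. Hence the $B_n$ converge to an element $B\in H^\circ(K\langle\tau^{-1}\rangle)$. By \eqref{mn}, each $X_n$ commutes with $\gamma\otimes\sigma$, and so does $h$. Passing to the limit in \eqref{conj} for $|\cdot|_1$ gives Proposition \ref{key}(1).

\subsection{Submodules of rank one}

\begin{lem}\label{rankone}
Let $V\in\Rep(H)$, $\xi\in V\otimes\R_e$ and $b\in\ZZ_p$. If $(\vartheta+\Omega)\xi=b\xi$, then $E_i\xi=0$ for $1\leq i\leq l$.
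\end{lem}
\begin{proof}
Choose $\rho$ which is the radius of infinitely many blocks, and $\eta>1$, such that $\xi$ converges on $J=[\rho/\eta,\rho\eta]$. Below, $O(\epsilon)$ denotes an element whose norm $|\cdot|_\rho$ is at most a constant times $\epsilon$, the constant being independent of $n$. All indices $n$ are taken large.

Put $\xi_n=B_n^{-1}\xi$. By \eqref{size} and \eqref{small},
$$|\xi_n|_J\leq p^{cm_n}|\xi|_J,\qquad(\vartheta+h-b)\xi_n=-R_n\xi_n.$$

We first show that $\xi_n$ is very close to a monomial. Expand $\xi_n=\sum v_{i,w}\tau^i$, where $i\in\ZZ$ and $v_{i,w}\in V$ has weight $w$ for $T$. If $i\notin[-m_n^2,m_n^2]$, then
$$|v_{i,w}\tau^i|_\rho\leq\eta^{-m_n^2}|\xi_n|_J.$$
Among the remaining pairs $(i,w)$, at most one satisfies $|i+w(h)-b|<\delta_n$, since the difference of two such pairs would contradict \eqref{nonres}. For all the others, $(i+w(h)-b)v_{i,w}\tau^i$ is a term of $-R_n\xi_n$, and so
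$$|v_{i,w}\tau^i|_\rho\leq\delta_n^{-1}|R_n\xi_n|_\rho\leq p^{-m_n^2}|\xi_n|_J.$$
Hence there are $\kappa>0$ and monomials $y_n=v_n\tau^{i_n}$, with $v_n\in V$, such that
\begin{equation}\label{mono}
\xi_n=y_n+O(\epsilon_n),\qquad\epsilon_n=p^{-\kappa m_n^2}.
\end{equation}

Next let $n$ satisfy $\rho_n=\rho$. By \eqref{an}, both $X_n$ and $\exp(X_n)$ are $O(1)$. Since $\xi_{n-1}=\exp(X_n)\xi_n$, equation \eqref{mono} gives
$$y_n+X_ny_n+\tfrac12X_n^2y_n+\cdots=y_{n-1}+O(\epsilon_{n-1}).$$
The summands on the left are monomials of pairwise distinct degrees, while $y_{n-1}$ is a single monomial. So at least one of $y_n$ and $X_ny_n$ is $O(\epsilon_{n-1})$. In both cases $X_ny_n=O(\epsilon_{n-1})$, and hence $X_n\xi_n=O(\epsilon_{n-1})$. Using the lower bound in \eqref{an}, we conclude that
\begin{equation}\label{step}
E_n\xi_n=O(\epsilon_{n-1}),\qquad\xi_{n-1}-\xi_n=(\exp(X_n)-1)\xi_n=O(\epsilon_{n-1}).
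\end{equation}

Finally, let $\{n_0+1,\dots,n_0+l\}$ be a block of radius $\rho$. Applying \eqref{step} to its $l$ elements gives $E_i\xi_{n_0}=O(\epsilon_{n_0})$ for $1\leq i\leq l$. Put $V'=\bigcap_i\ker E_i$. The map $(E_1,\dots,E_l)$ is injective on a complement of $V'$ in $V$. So we can write $\xi_{n_0}=\xi'+\xi''$ with $\xi'\in V'\otimes K_J$ and $\xi''=O(\epsilon_{n_0})$. As $B_{n_0}$ fixes $V'$ pointwise,
$$E_i\xi=E_i(\xi'+B_{n_0}\xi'')=E_iB_{n_0}\xi''=O\bigl(p^{cm_{n_0}-\kappa m_{n_0}^2}\bigr).$$
There are infinitely many blocks of radius $\rho$, so $E_i\xi=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(3)]
The functor factors through $\Rep(H^\circ)$, so its monodromy group lies in $H^\circ$. Put $N=[H^\circ,H^\circ]$. A rank one submodule of $(V\otimes\R_e,\vartheta+\Omega)$ is a Robba module. By Theorem \ref{fuchs}, it has a generator $\xi$ as in Lemma \ref{rankone}. The $E_i$ generate the Lie algebra of the connected group $N$, so $\xi\in V^N\otimes\R_e$. By Lemma \ref{chevalley}, the monodromy group contains $N$.

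The torus $T$ maps onto $H^\circ/N$. A nontrivial character $\chi$ of $H^\circ/N$ gives the module $(\R_e,\vartheta+\chi(h))$, which is nontrivial by \eqref{generic}. Hence the monodromy group maps onto $H^\circ/N$.
\end{proof}

\section{The inverse Galois problem}

\subsection{The inverse problem for Robba modules}

\begin{proof}[Proof of Theorem \ref{local}(1)]
Let $\pi^\Rob\to G$ be surjective. By Lemma \ref{finite}, $\pi_0(G)$ is cyclic of some order $e$ prime to $p$, and it is the Galois group of the extension $\R_e/\R$. The preimage $\pi'$ of $G^\circ$ is therefore the Tannakian group of the Robba modules over $\R_e$. We have
$$\Hom(\pi',\Gm)=\ZZ_p/\ZZ,\qquad\Hom(\pi',\Ga)=\R_e/\vartheta\R_e=C,$$
the first by Theorem \ref{fuchs}. The group $\pi_0(G)$ acts on both through pullback by powers of $\sigma$. This action is trivial, since $\sigma$ fixes the operators $\vartheta+a$ and the constants. As $\Hom(G^\circ,\Gm)$ and $\Hom(G^\circ,\Ga)$ embed equivariantly in these groups, (b) and (c) follow.

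Conversely, assume (a), (b) and (c). Take $T$ and $\Pi$ from Lemma \ref{torus}. By (a) and minimality, $\Pi$ is generated by an element $\gamma$ of order $e$ prime to $p$. Apply Proposition \ref{key} to $H=G_1$, and define a $G_1$-object over $\R$ by
$$F(V)=(V\otimes\R_e)^{\gamma\otimes\sigma},\qquad\nabla=e^{-1}(\vartheta+\Omega).$$
Its base change to $\R_e$ is the object of Proposition \ref{key}(3). So $F(V)$ is a Robba module by (R2), and the monodromy group contains $G_1^\circ$. A nontrivial character of $\pi_0(G_1)$ is sent to a module $(\R,\theta+j/e)$ with $e\nmid j$, which is nontrivial. Hence $F$ defines a surjection $\pi^\Rob\to G_1$.

By Lemma \ref{unip} for $G_1$, the induced surjection $\pi^\Rob\to L$ satisfies $m_W(U_1)\leq\dim H^1(\pi^\Rob,W)$ for all $W$. The space $U_0$ is dual to $\Hom(G^\circ,\Ga)$. By (b) and (c) it is a trivial representation of dimension at most $1=\dim\R/\theta\R$. Since $U_0$ and $U_1$ have no common constituent, Lemma \ref{unip} gives a surjection $\pi^\Rob\to G$.
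\end{proof}

\subsection{The inverse problem for solvable modules}

Let $I^w\subset I$ be the wild inertia group, and put $I^t=I/I^w$. We first restate Theorem \ref{turrittin} in terms of groups.

\begin{prop}\label{fibre}
We have $\pi^\sol\cong\pi^\Rob\times_{I^t}I$.
\end{prop}
\begin{proof}
Both $\pi^\Rob$ and $I$ are quotients of $\pi^\sol$. By Lemma \ref{finite}, the corresponding subcategories intersect in $\Rep(I^t)$. By Goursat's lemma, the image of $\pi^\sol$ in $\pi^\Rob\times I$ is the fibre product.

For injectivity, let $M$ be solvable, and take $\R'$ as in Theorem \ref{turrittin}, with variable $z$. It suffices to embed $M$ in $M_0\otimes_\R\R'$ for some Robba module $M_0$ over $\R$. By \eqref{dominant}, after rescaling $z$ we have $t=z^d(1+y)$ with $d\geq1$ and $|y|_\rho<1$ for $\rho$ close to $1$. Write $d=p^ae$ with $p\nmid e$. By (R3), $M\otimes\R'$ is the pullback under $\tau\mapsto z^{p^a}$ of a Robba module $M_1$ over $\R_e$.

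Let $M_0$ be $M_1$ regarded as a module over $\R$. Then $M_0\otimes\R_e=\bigoplus_i(\sigma^i)^*M_1$, so $M_0$ is a Robba module by (R2). Moreover, $M\otimes\R'$ is a summand of the pullback of $M_0$ under $t\mapsto z^d$. By (R4), this pullback is isomorphic to $M_0\otimes_\R\R'$. Thus $M\subset M\otimes\R'\subset M_0\otimes\R'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(2)]
By Proposition \ref{fibre}, $I^w$ is a normal pro-$p$ subgroup of $\pi^\sol$ with quotient $\pi^\Rob$. If $G$ is a quotient of $\pi^\sol$, we take for $P$ the image of $I^w$ and apply part (1).

Conversely, let $P$ be as in the statement. Choose a cyclic subgroup $\mu\subset\pi_0(G)$ mapping isomorphically to $\pi_0(G/P)$, and let $G'\subset G$ be its preimage. The map $G'\to G/P$ induces isomorphisms on Lie algebras and on component groups. So $G'$ satisfies (a), (b) and (c), and there is a surjection $\pi^\Rob\to G'$. By Lemma \ref{finite}, its composite with $G'\to\mu$ comes from a surjection $I\to I^t\to\mu$.

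This surjection lifts to a surjection $I\to P\rtimes\mu$, by the following standard argument. Let $e=|\mu|$, and let $\overline P$ be the Frattini quotient of $P$. The Artin--Schreier group of $k((\tau))$ is $\bigoplus_{j>0,\,p\nmid j}k\tau^{-j}$, which contains every simple $\FF_p[\mu]$-module infinitely often. So there is a surjective lift $I\to\overline P\rtimes\mu$. It lifts to $P\rtimes\mu$ because $\mathrm{cd}_p(I)\leq1$, and the lift is surjective by the Frattini property.

The connected group $G^\circ$ centralizes the finite normal subgroup $P$. We thus obtain a homomorphism
$$\pi^\sol=\pi^\Rob\times_{I^t}I\longrightarrow G'\times_\mu(P\rtimes\mu)=P\rtimes G'.$$
It is surjective, since $I^w$ maps onto $P$. Finally, $G=PG'$ is a quotient of $P\rtimes G'$.
\end{proof}

\subsection{The inverse problem over affine curves}

Put $r=2g+s-1$. We use three facts about connected Galois \'etale covers $Y\to X$ with finite group $\Pi$.
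\begin{enumerate}[(C1)]
\item Such a cover exists if and only if $\Pi/p(\Pi)$ is generated by $r$ elements. It can then be chosen tamely ramified away from any one prescribed point at infinity (\cite{Ray94}; Theorem 6.2 of \cite{Har94}).
\item For a prime $\ell\neq p$, the group $\Pi$ has the same integer-valued character on $H^1_\rig(Y)$ and on $H^1(Y,\QQ_\ell)$. This follows from the Lefschetz formula on the compactification of $Y$ and the residue sequence.
\item If $p\nmid|\Pi|$, then $H^1_\rig(Y)\cong C\oplus C[\Pi]^{r-1}$, by (C2) and the Grothendieck--Ogg--Shafarevich formula.
\end{enumerate}
Let $A_Y^\dagger$ be the finite \'etale $A^\dagger$-algebra lifting $Y$. The cover defines a surjection $\pi(X)\to\Pi$, under which $W\in\Rep(\Pi)$ corresponds to $(W\otimes A_Y^\dagger)^\Pi$. Hence
\begin{equation}\label{cover}
H^1(\pi(X),W)=(W\otimes H^1_\rig(Y))^\Pi.
\end{equation}

Let $Q$ be the largest quotient of $\pi_0(G)$ of order prime to $p$.

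\begin{lem}\label{gen}
$G/p(G)$ is topologically generated by $r$ elements if and only if $Q$ is generated by $r$ elements and
\begin{equation}\label{mult}
m_W(U^\ab)\leq(r-1)\dim W+\dim W^Q
\end{equation}
for every irreducible representation $W$ of $Q$.
\end{lem}
\begin{proof}
Elements of $p$-power order are dense in a torus, and tori generate $L^\circ$, so $L^\circ\subset p(L)$. Elements of $p$-power order in $\pi_0(G)$ lift to such elements of a finite subgroup of $L$. Hence $L/p(L)=Q$, and $G/p(G)=U'\rtimes Q$ for a quotient $U'$ of $U$.

Let $U_Q$ be the space of coinvariants of $p(L)$ on $U^\ab$. Then $U'^{\,\ab}$ is a quotient of $U_Q$. It equals $U_Q$, because the quotient $U_Q\rtimes Q$ of $G$ has no nontrivial element of $p$-power order.

Now apply Lemma \ref{unip} to $U'\rtimes Q$, with $\pi$ the proalgebraic completion of the free group $F_r$ of rank $r$. The functor $H^1(\pi,-)=H^1(F_r,-)$ is right exact, so \eqref{cd} holds. For any surjection $F_r\to Q$, the dimension of $H^1(F_r,W)$ is the right side of \eqref{mult}.
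\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Let $\pi(X)\to G$ be surjective. The quotient $Q$ defines a connected Galois \'etale $A^\dagger$-algebra $A'$ with group $Q$. The ring of integers $A^{\dagger\circ}$ of $A^\dagger$ is regular, and henselian along its special fibre. Since $p\nmid|Q|$, Abhyankar's lemma shows that, after enlarging $K$, the normalization of $A^{\dagger\circ}$ in $A'$ is unramified at the generic point of the special fibre. It is then \'etale by Zariski--Nagata purity. So $A'=A_Y^\dagger$ for a cover $Y\to X$ with group $Q$. By (C1), $Q$ is generated by $r$ elements. Lemma \ref{unip}, (C3) and \eqref{cover} give \eqref{mult}. By Lemma \ref{gen}, $G/p(G)$ is topologically generated by $r$ elements.

Conversely, assume the two conditions of Lemma \ref{gen}. Let $u$ be a nonconstant invertible function on $X$. Then $s\geq2$, and we may assume that $u$ has order $d\neq0$ at $x_1$. Take $T$ and $\Pi$ from Lemma \ref{torus}.

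\emph{Step 1: a finite cover.} Choose $r$ elements of $\Pi$ whose images generate $Q$. Together with $p(\Pi)$ they generate a subgroup mapping onto $\pi_0(G)$, which is $\Pi$ by minimality. So $\Pi/p(\Pi)$ is generated by $r$ elements.

Take a prime $\ell\nmid p|\Pi|$, and put $n=\dim U_0$ and $D=\ker(\FF_\ell[\pi_0(G)]\to\FF_\ell[Q])$. The group $p(\Pi)$ has no nonzero coinvariants on $D$, so $D^n\subset p(D^n\rtimes\Pi)$. By (C1), there is a cover of $X$ with group $D^n\rtimes\Pi$ which is tame at $x_1$. Let $Y$ be its quotient by $D^n$.

Then $H^1(Y,\FF_\ell)=H^1(Y,\ZZ_\ell)/\ell$ contains the dual of $D^n$, which is isomorphic to $D^n$. Since $H^1(Y,\ZZ_\ell)$ is torsion free and $\ell\nmid|\Pi|$, (C2) shows that $H^1_\rig(Y)$ contains $n$ copies of $\ker(C[\pi_0(G)]\to C[Q])$. Consequently
\begin{equation}\label{enough}
m_W(U_0)\leq\dim(W\otimes H^1_\rig(Y))^\Pi
\end{equation}
for every irreducible representation $W$ of $\pi_0(G)$ that does not factor through $Q$. For those that do, \eqref{enough} follows from \eqref{mult} and (C3), applied to the subcover with group $Q$.

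\emph{Step 2: twisting by a torus.} Fix a point of the compactification of $Y$ above $x_1$. Its inertia group is cyclic of order $e$ prime to $p$, and the corresponding factor of $A_Y^\dagger\otimes\E_{x_1}^\dagger$ is $\E_e^\dagger$. Let $\gamma\in\Pi$ be the generator acting as $\sigma$. Apply Proposition \ref{key} to $H=G_1$ with $\Lambda_0=de\Lambda$, and write $h=deh'$ with $h'\in\Lambda$.

Lift $u$ to a unit $\tilde u$ of $A^{\dagger\circ}$, and define
$$F_0(V)=(V\otimes A_Y^\dagger)^\Pi,\qquad\nabla=\mathrm d+h'\,\mathrm d\tilde u/\tilde u\qquad(V\in\Rep(G_1)).$$
Decomposing $V$ under $T$ writes $F_0(V)$ as a sum of isocrystals with finite monodromy, each twisted by the pullback under $u$ of a Kummer isocrystal with exponent in $\ZZ_p$. So $F_0$ is a $G_1$-object in overconvergent isocrystals.

By \eqref{dominant}, $\tilde u=at^d(1+y)$ at $x_1$. The binomial series define an element $(1+y)^{h'}\in T(\E_{x_1}^\dagger)$. Multiplication by it gives a horizontal isomorphism
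\begin{equation}\label{base}
F_0(V)\otimes\E_{x_1}^\dagger\cong\bigl((V\otimes\E_e^\dagger)^{\gamma\otimes\sigma},\ e^{-1}(\vartheta+h)\bigr),
\end{equation}
which is functorial and compatible with tensor products.

\emph{Step 3: patching.} Put
$$N(V)=\bigl((V\otimes\E_e^\dagger)^{\gamma\otimes\sigma},\ e^{-1}(\vartheta+\Omega)\bigr).$$
By \eqref{base} and Proposition \ref{key}(1), $B^{-1}$ identifies $N(V)\otimes\E_{x_1}$ with $F_0(V)\otimes\E_{x_1}$. Let $F(V)$ be the overconvergent isocrystal obtained from $F_0(V)$ and $N(V)$ by Lemma \ref{patch}. It is functorial in $V$, and there are natural maps $F(V)\otimes F(V')\to F(V\otimes V')$. We have $F\otimes\widehat A=F_0\otimes\widehat A$, so $F$ is an exact tensor functor by faithful flatness.

The base change of $F$ to $\R_e$ at $x_1$ is the object of Proposition \ref{key}(3). Hence the monodromy group of $F$ contains $G_1^\circ$. On representations of $\pi_0(G_1)=\pi_0(G)$, both $h$ and $\Omega$ act as zero and $B$ acts as the identity. There $F$ is the functor defined by the connected cover $Y$. Thus $F$ defines a surjection $\pi(X)\to G_1$.

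\emph{Step 4: the unipotent radical.} Consider the induced surjection $\pi(X)\to L$. The inequality $m_W(U^\ab)\leq\dim H^1(\pi(X),W)$ holds for the constituents of $U_1$ by Lemma \ref{unip} applied to $G_1$. It holds for the constituents of $U_0$ by \eqref{cover} and \eqref{enough}. Lemma \ref{unip} now gives a surjection $\pi(X)\to G$.
\end{proof}

Combining Theorem \ref{global} with Lemma \ref{gen} and (C1), we obtain two special cases.

\begin{cor}
Let $X$ be as in Theorem \ref{global}.
\begin{enumerate}[(1)]
\item A connected group $G$ is the monodromy group of an overconvergent isocrystal on $X$ if and only if $\dim\Hom(G,\Ga)\leq2g+s-1$.
\item A group $G$ with $G^\circ$ semisimple is such a monodromy group if and only if $\pi_0(G)$ is the Galois group of a connected \'etale cover of $X$.
\end{enumerate}
\end{cor}

\begin{rmk}\label{limits}
The condition on $G/p(G)$ is not sufficient without the two hypotheses of Theorem \ref{global}. A rank one isocrystal on the affine line has the form $\mathrm d+\mathrm df$. Its $p^n$-th power is trivialized by $\exp(-p^nf)$ for large $n$. So $\Gm$ does not occur there, although $p(\Gm)=\Gm$.

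In the same way, on the curve $\Gm$ some power of any rank one isocrystal has the form $\mathrm d+a\,\mathrm dt/t$, which is invariant under $t\mapsto-t$. For odd $p$, an isocrystal on $\Gm$ with group $\mathrm O_2$ would give a rank one isocrystal of infinite order on the double cover, sent to its dual by this involution. So $\mathrm O_2$ does not occur on $\Gm$, although $\mathrm O_2/p(\mathrm O_2)$ is cyclic. We do not give a criterion in the global cases excluded from Theorem \ref{global}.
\end{rmk}

\begin{thebibliography}{MvdP03}

\bibitem[And02]{And02} Y.~Andr\'e. Filtrations de type Hasse--Arf et monodromie $p$-adique. \emph{Invent. Math.} 148, 2002.

\bibitem[AK70]{AK70} D.~V. Anosov and A.~B. Katok. New examples in smooth ergodic theory. Ergodic diffeomorphisms. \emph{Trans. Moscow Math. Soc.} 23, 1970.

\bibitem[BS64]{BS64} A.~Borel and J.-P. Serre. Th\'eor\`emes de finitude en cohomologie galoisienne. \emph{Comment. Math. Helv.} 39, 1964.

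\bibitem[CD94]{CD94} G.~Christol and B.~Dwork. Modules diff\'erentiels sur les couronnes. \emph{Ann. Inst. Fourier} 44, 1994.

\bibitem[CM97]{CM97} G.~Christol and Z.~Mebkhout. Sur le th\'eor\`eme de l'indice des \'equations diff\'erentielles $p$-adiques II. \emph{Ann. of Math.} 146, 1997.

\bibitem[Cre92]{Cre92} R.~Crew. $F$-isocrystals and their monodromy groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 25, 1992.

\bibitem[Cre98]{Cre98} R.~Crew. Finiteness theorems for the cohomology of an overconvergent isocrystal on a curve. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 31, 1998.

\bibitem[Har94]{Har94} D.~Harbater. Abhyankar's conjecture on Galois groups over curves. \emph{Invent. Math.} 117, 1994.

\bibitem[Ked04]{Ked04} K.~S. Kedlaya. A $p$-adic local monodromy theorem. \emph{Ann. of Math.} 160, 2004.

\bibitem[Ked10]{Ked10} K.~S. Kedlaya. \emph{$p$-adic Differential Equations}. Cambridge University Press, 2010.

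\bibitem[Ked15]{Ked15} K.~S. Kedlaya. Local and global structure of connections on nonarchimedean curves. \emph{Compos. Math.} 151, 2015.

\bibitem[KS17]{KS17} K.~S. Kedlaya and A.~Shiho. Corrigendum: Local and global structure of connections on nonarchimedean curves. \emph{Compos. Math.} 153, 2017.

\bibitem[Kov69]{Kov69} J.~Kovacic. The inverse problem in the Galois theory of differential fields. \emph{Ann. of Math.} 89, 1969.

\bibitem[MvdP03]{MvdP03} B.~H. Matzat and M.~van der Put. Iterative differential equations and the Abhyankar conjecture. \emph{J. Reine Angew. Math.} 557, 2003.

\bibitem[Meb02]{Meb02} Z.~Mebkhout. Analogue $p$-adique du th\'eor\`eme de Turrittin et le th\'eor\`eme de la monodromie $p$-adique. \emph{Invent. Math.} 148, 2002.

\bibitem[MS96]{MS96} C.~Mitschi and M.~F. Singer. On Ramis's solution of the local inverse problem of differential Galois theory. \emph{J. Pure Appl. Algebra} 110, 1996.

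\bibitem[vdPS03]{vdPS03} M.~van der Put and M.~F. Singer. \emph{Galois Theory of Linear Differential Equations}. Springer, 2003.

\bibitem[Ram96]{Ram96} J.-P. Ramis. About the inverse problem in differential Galois theory: the differential Abhyankar conjecture. In \emph{The Stokes Phenomenon and Hilbert's 16th Problem}. World Scientific, 1996.

\bibitem[Ray94]{Ray94} M.~Raynaud. Rev\^etements de la droite affine en caract\'eristique $p>0$ et conjecture d'Abhyankar. \emph{Invent. Math.} 116, 1994.

\bibitem[Wan22]{Wan22} P.~Wang. On generalized Fuchs theorem over $p$-adic polyannuli. arXiv:2206.13065, 2022.

\bibitem[XZ22]{XZ22} D.~Xu and X.~Zhu. Bessel $F$-isocrystals for reductive groups. \emph{Invent. Math.} 227, 2022.

\end{thebibliography}

\end{document}
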